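\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\wt}{\widetilde}
\newcommand{\met}{\mathrm{met}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
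\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textbf{METABELIAN POINTS ON GENUS ONE CURVES OVER GLOBAL FUNCTION FIELDS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mazur has suggested that every genus one curve over $\Q$ has a point over a metabelian extension. We prove the analogue over a global function field for all curves of odd period with $j \neq 0, 1728$, and for curves of arbitrary period whose Jacobian has split multiplicative reduction at a place of odd degree. Nothing is assumed about local points or about the Galois action on torsion. The extension is normal, and it is separable if the period is prime to the characteristic. Abelian extensions do not suffice for any Jacobian with nonconstant $j$-invariant. One ingredient is a Grunwald--Wang theorem for anticyclotomic characters which also controls the central zeros of the twisted $L$-functions.
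\end{abstract}

\tableofcontents

\section{Introduction}

A torsor under an algebraic group over a field $K$ becomes trivial over some finite extension, and one would like that extension to be as simple as possible. For tori over global function fields, Rosengarten \cite[Cor.\,1.5]{rosengarten} shows that it may always be taken abelian. His proof rests on arithmetic duality, which decides completely whether a class vanishes.

For an elliptic curve $E$, the torsors are the genus one curves $X$ with Jacobian $E$, and the order of $X$ in $\HH^1(K, E)$ is its period. Here duality is no longer enough. To split a class one has to produce new rational points on $E$, and the Tate--Shafarevich group is not known to be finite. There are two natural questions.
\\

\noindent (1) Does $X$ have a point over a solvable extension of $K$?
\\

\noindent (2) If so, how small can the derived length be made? In particular, can it be bounded independently of the period?
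\\

P\'al \cite{pal} proved that curves of genus $0$, $2$, $3$ and $4$ have solvable points over every field, and he studied genus one over complete discretely valued fields in \cite{pallocal}. The work closest to ours is that of \c{C}iperiani and Wiles \cite{cw}. They answer (1) over $\Q$ when $E$ is semistable and $X$ has points everywhere locally; see \cite{kim} for a recent approach through Kolyvagin's conjecture. As for (2), Clark \cite{clark} constructs genus one curves over number fields with no abelian point, and he records Mazur's suggestion that over $\Q$ derived length two should always be enough. This paper concerns the function field form of that suggestion.

\begin{definition}
A variety over $K$ has a {\em metabelian point} if it has a point over a finite normal extension $L/K$ such that $\mathrm{Aut}(L/K)$ has abelian commutator subgroup. It has a {\em separable metabelian point} if $L/K$ can moreover be taken Galois.
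\end{definition}

\begin{theorem}
\label{main}
Let $K$ be a global function field of characteristic $p$, and let $X$ be a smooth projective genus one curve over $K$ with Jacobian $E$. Assume one of the following.
\begin{itemize}
\item[(i)] The period of $X$ is odd, and $j(E) \neq 0, 1728$.
\item[(ii)] $E$ has split multiplicative reduction at a place of odd degree.
\end{itemize}
Then $X$ has a metabelian point. If its period is prime to $p$, then it has a separable metabelian point.
\end{theorem}

Degrees of places are taken over the full constant field. Case (ii) includes the classical setting of Drinfeld modular parametrizations, where $K = \mathbf{F}_q(t)$ and $E$ is split multiplicative at infinity. It also bounds the derived length for the remaining even periods.

\begin{corollary}
\label{three}
Let $E$ be an elliptic curve over a global function field $K$ with $j(E) \neq 0, 1728$. There is a finite abelian extension $K'/K$ such that every $E$-torsor over $K'$ has a metabelian point. In particular, every $E$-torsor over $K$ has a point over a normal extension whose automorphism group has derived length at most $3$.
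\end{corollary}

\begin{proof}
If $j(E)$ is constant, take $K' = K$ and use Lemma \ref{easy} below. Otherwise $E$ becomes split multiplicative, above a pole of $j(E)$, over a separable extension of degree at most $2$. After a constant extension that place has degree one, and Theorem \ref{main}(ii) applies.
\end{proof}

The derived length in Theorem \ref{main} is best possible.

\begin{proposition}
\label{sharp}
If $j(E)$ is nonconstant, then for all but finitely many primes $\ell$ there is an $E$-torsor of period $\ell$ with no point over any abelian extension of $K$.
\end{proposition}

\begin{remark}
We do not obtain the function field form of Mazur's suggestion in every case. Curves with $j = 0, 1728$ are not treated, and for even period outside case (ii) we only have Corollary \ref{three}. Also, unlike in \cite{rosengarten}, the extension we use for the $p$-primary part of a class may be inseparable.
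\end{remark}

Here is the plan of the proof. Let $\ell \neq p$ be a prime, and let $\xi$ be an $\ell$-primary class. We choose a quadratic extension $F/K_1$ inside the maximal abelian extension of $K$. Over a constant extension of $F$ we then look for an anticyclotomic character $\chi$ of order $N = \ell^m$, where $N$ is far larger than the order of $\xi$. Let $L$ be the field cut out by $\chi$, and let $A$ be the kernel of the norm from the Weil restriction of $E_L$ to $E$. There is an isogeny $\lambda\colon A \to A$ with kernel $E[N]$. The rational points of $A$ therefore give classes in $\HH^1(-, E[N])$, and the associated torsors are split by $L$. This is visibility in the sense of Cremona and Mazur \cite{cm}.

We impose two requirements on $\chi$. The first is that the $\lambda$-Selmer group of $A$ be generated, up to an error independent of $N$, by a class of which $\xi$ is a multiple. The second is that the twists of $E$ by the powers of $\chi$ have analytic rank one. By Qiu's Gross--Zagier formula \cite{qiu}, rational points then account for a subgroup of order at least $N/\ell$ in that Selmer group. For large $N$ there is no room for this subgroup to miss $\xi$. Because bounded errors do no harm, the argument applies to small primes and to reducible $E[\ell]$. Because $\chi$ may ramify where $\xi$ is locally nontrivial, no extra layer is spent on local obstructions.

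The use of Heegner points and auxiliary ramified primes to split classes comes from \cite{cw}, which builds on Kolyvagin's method. The comparison of Selmer groups of $E$ and $A$, and their control by auxiliary places, follow Mazur and Rubin \cite{mr, mrstability}. Our nonvanishing argument is an instance of Katz's method of moments \cite{katz}.

In \S\ref{gwsection} we construct characters with given local components and analytic rank at most one. In \S\ref{selmersection} we choose the local components so as to make the Selmer group nearly cyclic. The results above are deduced in \S\ref{splitsection}.

\section{A Grunwald--Wang theorem with nonvanishing}
\label{gwsection}

In this section and the next, $E$ is an elliptic curve with nonconstant $j$-invariant over a global function field $K$ with constant field $k$, and $\ell \neq p$ is a prime. We write $k_r$ for the extension of $k$ of degree $r$, and we put $T := T_\ell E$, $V := T \otimes \Q_\ell$ and $W := E[\ell^\infty]$. By Igusa's theorem \cite{igusa}, the geometric monodromy group of $T$ is open in $\SL(T)$, and equals $\SL(T)$ for almost all $\ell$. The letter $N$ denotes a power of $\ell$.

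Fix a separable quadratic extension $F/K$ that is ramified at some place, so that its constant field is also $k$. Let $\tau$ generate $\Gal(F/K)$. Let $\calD$ be the closed commutator subgroup of $\Gal(F_s/F\overline{k})$. Its image in $\SL(T)$ is open.

\begin{lemma}
\label{beta}
There is a constant $\beta$ such that every coset of $\calD$ in $\Gal(F_s/F)$ contains an element with at most $\beta$ fixed points on $W$.
\end{lemma}

\begin{proof}
For $g \in \GL(T)$, the polynomial $h \mapsto \det(gh - 1)$ is not identically zero on $\SL(V)$. It is therefore nonzero at some $h$ in the image of $\calD$. For this $h$, its valuation is unchanged by a small change in $g$. That valuation determines the number of fixed points of $gh$ on $W$, so the lemma follows from the compactness of $\GL(T)$.
\end{proof}

The same $\beta$ serves for every finite constant extension $F'$ of $F$. Call a place $w$ of $F'$ {\em $N$-quiet} if $E$ has good reduction at $w$ and $\#E(F'_w)[N] \leq \beta$. If $w$ is $N$-quiet, then so is $\tau w$.

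For the rest of this section, fix $N$, and assume that $\mu_4 \subset F$ if $\ell = 2$. Fix a finite $\tau$-stable set $\Sigma$ of places of $F$ containing the bad places of $E$ and the places ramified over $K$. Fix also characters $\eta_w \in \HH^1(F_w, \Z/N)$ for $w \in \Sigma$.

\begin{lemma}
\label{gw}
There is $\eta^0 \in \HH^1(F, \Z/N)$ which restricts to $\eta_w$ for all $w \in \Sigma$, and which is unramified outside $\Sigma$ and a single $N$-quiet place $w_0 \notin \Sigma$.
\end{lemma}

\begin{proof}
Let $\Delta \subset F^\times/F^{\times N}$ be the finite group of classes whose valuations outside $\Sigma$ are divisible by $N$. Since $\ell$ is odd or $\mu_4 \subset F$, it injects into $F(\mu_N)^\times/F(\mu_N)^{\times N}$. Thus $M := F(\mu_N, \Delta^{1/N})$ has Galois group $\Hom(\Delta, \mu_N)$ over $F(\mu_N)$. Identify $\mu_N$ with $\Z/N$, view the $\eta_w$ as characters of $F_w^\times$, and consider the element $a \mapsto -\sum_{w \in \Sigma} \eta_w(a)$ of this group. The group $\calD$ acts trivially on $M$. By Lemma \ref{beta} and the Chebotarev theorem for $M(E[N])/F$, our element is a Frobenius at some $N$-quiet place $w_0 \notin \Sigma$.

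Define a character of $\prod_{w \in \Sigma} F_w^\times \times \prod_{w \notin \Sigma} \mathcal{O}_w^\times$ by taking $\eta_w$ on $\Sigma$, the $N$th power residue symbol at $w_0$, and zero elsewhere. By the choice of $w_0$, it vanishes on the intersection of this group with $F^\times \mathbf{A}_F^{\times N}$. So it is a character of an open subgroup of $\mathbf{A}_F^\times/F^\times\mathbf{A}_F^{\times N}$. Any extension of it to the whole group gives the required $\eta^0$.
\end{proof}

We now move $\eta^0$ in an algebraic family. Let $C$ be the smooth projective curve with function field $F$, let $g$ be its genus, and let $\mathfrak{m}$ be the reduced divisor supported on $\Sigma \cup \{w_0, \tau w_0\}$. Choose a place $y$ outside $\mathfrak{m}$ and put $D := ny$. Here $n$ is divisible by $N \cdot \#\GL_2(\Z/N)$, and is so large that
\[
\delta := \deg D > 2(g + \deg \mathfrak{m}) + 16.
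\]
Put $k' := k(\mu_N)$, and let $\calA$ be the affine space over $k$ whose points are the $f \in \HH^0(C, \mathcal{O}(D)) \otimes_k k'$ with $f \equiv 1 \bmod \mathfrak{m}$.

The Lang isogeny of the torus $\mathbf{T} := \mathrm{R}_{k'/k}\mathbf{G}_{\rm m}$ has group $k'^\times$. Pushing out along a surjection $k'^\times \to \Z/N$ gives a $\Z/N$-torsor over $\mathbf{T}$. Frobenius acts on its fibers over $\mathbf{T}(k_r)$ through a surjective homomorphism $\mathbf{T}(k_r) \to \Z/N$, induced by the norm. A point $f \in \calA(k_r)$ is an element of $\mathbf{T}(Fk_r)$, and pulling back the torsor gives $\eta_f \in \HH^1(Fk_r, \Z/N)$. Pullback is a homomorphism on points of $\mathbf{T}$. Hence $\eta_f$ is locally trivial above $\mathfrak{m}$, where $f$ is an $N$th power, and it is unramified at any place above which all valuations of $f$ are divisible by $N$. Set
\[
\chi_f := (1 - \tau)(\eta^0 + \eta_f).
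\]

\begin{lemma}
\label{density}
There is $\epsilon > 0$ such that, for all large primes $r$, the following holds for a proportion at least $\epsilon$ of the $f \in \calA(k_r)$: the character $\eta_f$ is unramified outside one $N$-quiet place.
\end{lemma}

\begin{proof}
For $r$ a large prime, $k' \otimes_k k_r$ is a field, say with $Q$ elements. Put $F'' := Fk'k_r$, and let $\Pic_{\mathfrak m}$ be the ray class group of $F''$ modulo $\mathfrak{m}$. Its degree zero part has order $h \sim Q^{g + \deg \mathfrak{m} - 1}$, so $\#\calA(k_r) \sim Q^\delta/h$. Choose $g_0 \in \calD$ with at most $\beta$ fixed points on $W$.

We count the places $w'$ of $F''$ of degree $\delta$ which have the same ray class as $D$, and whose Frobenius in $\Gal(F''(E[N])/F'')$ is conjugate to $g_0$. Each of them gives a different $f \in \calA(k_r)$, with divisor $w' - D$, and this $f$ has the required property.

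Expand the two conditions in the irreducible representations $\rho$ of $\Gal(F''(E[N])/F'')$ and the $\delta h$ characters $\theta$ of $\Pic_{\mathfrak m}/\langle D\rangle$. The conductors of the $\rho \otimes \theta$ are bounded independently of $r$. If $\rho \otimes \theta$ is geometrically nontrivial, then by Weil's theorem the sum of its traces over the places of degree $\delta$ is $O(Q^{\delta/2})$. Otherwise $\rho$ has dimension one and $\rho\theta = \zeta^{\deg}$ for some $\zeta$. In that case $\rho(g_0) = 1$, and $\zeta^\delta = \rho(D)\theta(D) = 1$ by the choice of $n$. So all of these main terms are positive. The count is therefore at least $c_1Q^\delta/h - c_2Q^{\delta/2}$, with $c_1, c_2 > 0$ independent of $r$. The first term dominates by the choice of $\delta$.
\end{proof}

\begin{lemma}
\label{monodromy}
Let $\psi$ be a complex character of $\Z/N$ of order greater than $2$. The proportion of $f \in \calA(k_r)$ with $\ord_{s=1} L(E/Fk_r, \psi\chi_f, s) \geq 2$ tends to zero as $r \to \infty$.
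\end{lemma}

\begin{proof}
Identify $\overline{\Q}_\ell$ with $\C$. The sheaves $V \otimes \psi\chi_f$ form a lisse sheaf of weight $-1$ on an open subset of $C \times \calA$. Its first direct image with compact supports is lisse on a dense open $\calA^\circ \subset \calA$, and is mixed of weights $\leq 0$. Let $\calH$ be the lisse quotient of weight zero \cite[3.3.1, 3.4.9]{deligne}. Its stalk at $f$ is $\HH^1(C_{\overline{k}}, j_*(V \otimes \psi\chi_f))$, and the order of vanishing in question is the multiplicity of $1$ as a root of the characteristic polynomial of Frobenius on this stalk.

Over $\overline{k}$, the point $f$ is a tuple of functions $f_i$, and $\eta_f$ is a sum of Kummer characters of order $N$ attached to them. For general $f$, the zeros of the $f_i$ and the $\tau f_i$ are simple and distinct. Then $\psi\chi_f$ ramifies at no fewer than $\delta$ points, and the Euler characteristic formula gives $\mathrm{rank}\,\calH \geq 2\delta - 4 > 8$.

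We estimate the moments of $\calH$. Put $Q := \#k_r$, and let $a_x$ be the Frobenius trace of $E$ at a good point $x \in C(k_r)$. Since $a_{\tau x} = a_x$ and $\chi_f(\tau x) = -\chi_f(x)$, the trace formula gives
\[
-\mathrm{tr}(\mathrm{Frob}_f \mid \calH) = \sum_{\{x, \tau x\}} Y_x(f) + O(Q^{-1/2}), \qquad Y_x(f) := \frac{2a_x}{Q}\,\mathrm{Re}\,\psi(\chi_f(x)).
\]
The sum is over the $\tau$-orbits in $C(k_r)$ that avoid $\mathfrak{m}$ and $y$, and we put $Y_x(f) := 0$ if $f(x)$ or $f(\tau x)$ is not invertible.

Let $f$ be uniformly distributed in $\calA(k_r)$. By Riemann--Roch, its values at any sixteen of the points occurring in the sum are independent and uniform in $k' \otimes k_r$. So any eight of the $Y_x$ are independent. They have mean zero, and $|Y_x| \leq 4Q^{-1/2}$. As $\psi^2 \neq 1$, the variance of $Y_x$ is $(2 + o(1))a_x^2/Q^2$. The sum of the variances is thus asymptotic to $Q^{-2}\sum_x a_x^2$, which tends to $1$ because $V$ is geometrically irreducible. On expanding powers of $\sum Y_x$, the terms in which some index occurs exactly once vanish, and those in which some index occurs at least three times contribute $O(Q^{-1/2})$. Hence the second and eighth moments of $\sum Y_x$ tend to the Gaussian values $1$ and $105$.

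Let $G$ be the geometric monodromy group of $\calH$, which is reductive by purity. Let $M_{2i}$ be the dimension of the $G$-invariants in $(\calH \otimes \calH^\vee)^{\otimes i}$. By the trace formula and purity, $M_{2i}$ is the upper limit, as $r \to \infty$, of the average of $|\mathrm{tr}(\mathrm{Frob}_f)|^{2i}$ over $\calA^\circ(k_r)$. The density of $\calA^\circ(k_r)$ in $\calA(k_r)$ tends to one, so $M_2 \leq 1$ and $M_8 \leq 105$.

The first inequality says that $\calH$ is geometrically irreducible. Its traces are real because $\tau\chi_f = -\chi_f$, so it is self-dual. Its arithmetic monodromy group therefore lies in an orthogonal or symplectic group $\mathcal{G}$, and the eighth moment of $\mathcal{G}$ is $105$. By Guralnick and Tiep \cite[Th.\,1.4]{gt}, in rank greater than $8$ a reductive subgroup of $\mathcal{G}$ with the same eighth moment contains the identity component of $\mathcal{G}$. On each component of $\mathcal{G}$, the elements whose characteristic polynomial has $1$ as a multiple root form a proper closed subset. Deligne's equidistribution theorem, applied to each coset of $G$ \cite[Ch.\,9]{ks}, now gives the result.
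\end{proof}

\begin{theorem}
\label{characters}
For every sufficiently large prime $r$, there is $\eta \in \HH^1(Fk_r, \Z/N)$ with the following properties.
\begin{itemize}
\item[(i)] Above each $w \in \Sigma$, it is the restriction of $\eta_w$.
\item[(ii)] Away from $\Sigma$ it ramifies at no more than two places, and these are $N$-quiet.
\item[(iii)] With $\chi := (1 - \tau)\eta$, one has $\ord_{s=1} L(E/Fk_r, \psi\chi, s) \leq 1$ for every character $\psi$ of $\Z/N$ of order greater than $2$.
\end{itemize}
\end{theorem}

\begin{proof}
For $r$ a large prime, $w_0$ stays a single $N$-quiet place of $Fk_r$. Take $\eta := \eta^0 + \eta_f$, where $f$ lies in the set of Lemma \ref{density} and outside the finitely many exceptional sets of Lemma \ref{monodromy}.
\end{proof}

\section{Cutting down Selmer groups}
\label{selmersection}

Let $M$ be a field containing $K$, and let $\chi \in \HH^1(M, \Z/N)$ correspond to the Galois algebra $L/M$ with generator $\sigma$. Put $A_\chi := \ker(\mathrm{Nm}\colon \mathrm{R}_{L/M}E \to E)$. This is an abelian variety, and $\lambda := \sigma - 1$ is an isogeny $A_\chi \to A_\chi$ with kernel $A_\chi \cap E = E[N]$. Define
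\[
\calL(\chi) := \ker\left[\HH^1(M, E[N]) \to \HH^1(M, A_\chi)\right] \simeq A_\chi(M)/\lambda A_\chi(M).
\]
This group is unchanged if $\chi$ is replaced by $-\chi$. By Shapiro's lemma,
\begin{equation}
\label{visible}
\text{every element of $\calL(\chi)$ maps to zero in $\HH^1(L, E)$.}
\end{equation}

\begin{lemma}
\label{local}
Let $M$ be a completion of a finite extension of $K$.
\begin{itemize}
\item[(i)] $\calL(\chi)$ is isotropic for the local Tate pairing on $\HH^1(M, E[N])$.
\item[(ii)] $\calL(0)$ maps to zero in $\HH^1(M, W)$.
\item[(iii)] If $E$ has good reduction and $\chi$ is unramified, then $\calL(\chi)$ consists of unramified classes.
\item[(iv)] If $E$ has good reduction and $\chi$ is totally ramified of order $N$, then $2\calL(\chi) \subset \chi \cup E(M)[N]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The principal polarization of $\mathrm{R}_{L/M}E$ restricts to a polarization $A_\chi \to A_\chi^\vee = (\mathrm{R}_{L/M}E)/E$ with kernel $E[N]$, and $\calL(\chi)$ is the Kummer image of this self-dual isogeny. Kummer images of dual isogenies are orthogonal \cite[App.\,B]{cesnavicius}. The pairing which the polarization defines on $E[N]$ is perfect and alternating, hence a unit multiple of the Weil pairing.

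(ii) This follows from (\ref{visible}), because $E(M) \otimes \Q_\ell/\Z_\ell = 0$.

(iii) Here $A_\chi$ has good reduction and $\lambda$ extends to an \'etale isogeny.

(iv) Write geometric points of $A_\chi$ as tuples $(Q_i)_{i \in \Z/N}$ of points of $E$ with sum zero. Then $(\sigma Q)_i = Q_{i+1}$, and a Galois element $g$ acts by $(gQ)_i = g(Q_{i - \chi(g)})$. All coordinates of a point $P \in A_\chi(M)$ have the same reduction $\overline{P}$, which is rational and killed by $N$. If $\lambda Q = 2P$, then $\overline{Q}_i = \overline{Q}_0 + 2i\overline{P}$, and summing over $i$ gives $N\overline{Q}_0 = 0$. After translating $Q$ by $E[N]$ we may assume that $\overline{Q}_0 = 0$. Then $gQ - Q \in E[N]$ reduces to $-2\chi(g)\overline{P}$. As reduction is bijective on $N$-torsion, this proves (iv).
\end{proof}

Let $\wt{K}$ denote the constant $\Z_\ell$-extension of $K$, and use the same notation for other global function fields. Only finitely many places of $\wt{K}$ lie above each place of $K$. For such a place $v$, let $\wt{K}_v$ be the union of the completions of the finite layers, and let $I_v$ be its inertia group. The residue field has no extension of degree divisible by $\ell$. So for an $\ell$-primary Galois module $M$,
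\begin{equation}
\label{inertia}
\HH^1(\wt{K}_v, M) \text{ is the group of Galois invariants in } \HH^1(I_v, M) = M_{I_v}(-1).
\end{equation}
In particular, unramified classes are trivial over $\wt{K}_v$. Also $\HH^1(\wt{K}_v, A[\ell^\infty]) = 0$ for any abelian variety $A$ with $(V_\ell A)_{I_v} = 0$. This applies to $E$ at its additive places.

Let $R$ be a nonempty finite set of places of $\wt{K}$. Let $\Sigma$ be a finite set of places of $K$ containing the bad places and those below $R$. We use the same letters for the corresponding sets of places in extensions. Let $K^\Sigma$ be the maximal separable extension of $K$ unramified outside $\Sigma$, and put
\begin{align*}
\calS_R(\wt{K}) &:= \{\xi \in \HH^1(\wt{K}, W) : \xi_v = 0 \text{ for all } v \notin R\}, \\
S_R(\wt{K}) &:= \{s \in \HH^1(\Gal(K^\Sigma/\wt{K}), T) : s_v = 0 \text{ for all } v \in \Sigma \smallsetminus R\}.
\end{align*}
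The second group is finitely generated over $\Z_\ell$.

\begin{lemma}
\label{divisible}
The maps $S_R(\wt{K}) \otimes \Q_\ell \to \calS_R(\wt{K})$ and $\calS_R(\wt{K}) \to \bigoplus_{v \in R} \HH^1(\wt{K}_v, W)$ are surjective. In particular, $\calS_R(\wt{K})$ is divisible.
\end{lemma}

\begin{proof}
On the projective curve with function field $\wt{K}$, let $j\colon U \hookrightarrow Y$ be the inclusion of the complement of $\Sigma$ into the complement of $R$. Every $\xi \in \calS_R(\wt{K})$ lifts to $\HH^1(Y, j_!W)$, hence to some $\HH^1(Y, j_!E[\ell^n])$. The curve $Y$ is affine, and its constant field has $\ell$-cohomological dimension zero. So $\HH^2(Y, j_!E[\ell]) = 0$, and the class lifts further to $\varprojlim \HH^1(Y, j_!E[\ell^n])$. This gives the first assertion.

For the second, the cokernel of $\HH^1(U, W) \to \bigoplus_{v \in \Sigma} \HH^1(\wt{K}_v, W)$ embeds in $\HH^2_c(U, W)$. This group vanishes because $W$ has no nonzero geometric coinvariants.
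\end{proof}

\begin{definition}
\label{admissible}
Let $F/K$ be a separable quadratic extension which is ramified somewhere, and let $R$ be a nonempty finite set of places of $\wt{K}$. The pair $(F, R)$ is {\em admissible} if the following hold.
\begin{itemize}
\item[(a)] At each $v \in R$, the reduction of $E$ is good or multiplicative. Moreover, either $v$ splits in $\wt{F}$ and $\mu_\ell \subset \wt{K}_v$, or else $\ell$ is odd, $v$ is inert in $\wt{F}$, and the place of $K$ below $v$ has norm $\equiv -1 \bmod \ell$.
\item[(b)] At each bad place $v$ of $\wt{K}$ which does not split in $\wt{F}$, the curve $E$ has split multiplicative reduction over $\wt{F}_v$. The number of such places outside $R$ is odd.
\end{itemize}
\end{definition}

Condition (a) allows anticyclotomic characters to ramify at $R$. Condition (b) is needed only in \S\ref{splitsection}, where it makes a root number equal to $-1$. From now on, $\Sigma$ also contains the places that ramify in $F$.

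\begin{proposition}
\label{selmer}
Let $(F, R)$ be admissible, and let $c \in S_R(\wt{F})$ be $\tau$-invariant and not torsion. There is a constant $B$ with the following property. For every $N$ and every sufficiently large finite layer $F_N$ of $\wt{F}/F$, there exist a class $c_N \in \HH^1(F_N, E[N])$ restricting to $c \bmod N$, a finite $\tau$-stable set $\Sigma_N \supset \Sigma$ of places of $F_N$, and a family $(\eta_w)_{w \in \Sigma_N}$ of local characters with values in $\Z/N$, such that the family $(\chi_w) := (1 - \tau)(\eta_w)$ satisfies:
\begin{itemize}
\item[(i)] $\chi_w$ is totally ramified of order $N$ for $w \in R$, and is zero for $w \in \Sigma \smallsetminus R$.
\item[(ii)] Let $Z \subset \HH^1(F_N, E[N])$ be the group of classes which are unramified outside $\Sigma_N$ and lie in $\calL(\chi_w)$ for all $w \in \Sigma_N$. Then $[Z : Z \cap \langle c_N \rangle] \leq B$.
\end{itemize}
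\end{proposition}

\begin{proof}
In this proof, $B$ denotes a power of $\ell$ that may grow from line to line, but depends neither on $N$ nor on $F_N$.

{\em Step 1: Choices independent of $N$.} Put $G := \Gal(K^\Sigma/\wt{F})$. Choose $s_1 = c, s_2, \dots, s_d \in S_R(\wt{F})$ which form a basis of $S_R(\wt{F}) \otimes \Q_\ell$ and satisfy $\tau s_i = \varepsilon_i s_i$ with $\varepsilon_i = \pm 1$. Fix cocycles representing them.

Let $H$ be the kernel of $G \to \GL(T)$. The group $G/H$ is a compact $\ell$-adic Lie group with Lie algebra $\mathfrak{sl}_2$, so $\HH^1(G/H, V) = 0$. Thus no nontrivial linear combination of the $s_i$ vanishes on $H$. As $V$ is absolutely irreducible, the image of $(s_i)_i\colon H \to T^d$ spans $V^d$, and so contains $\ell^aT^d$ for some $a$.

Let $J$ be whichever of $\{1, \dots, d\}$ and $\{2, \dots, d\}$ has even cardinality. Divide $J$ into $t$ pairs so that in every pair, with at most one exception, the two signs $\varepsilon_i$ agree. Call the exceptional pair {\em mixed}. Choose $\gamma \in G$ acting as a nontrivial unipotent on $T$. Replacing it by a power, we may assume that all $s_i(\gamma)$ lie in $\ell^aT$. Choose a basis $e_1, e_2$ of $T$ with $\gamma e_1 = e_1$ and $\gamma e_2 = e_2 + be_1$, where $b \neq 0$. To each pair $\pi = \{i, i'\}$ we can now attach an element $\gamma_\pi \in G$ with $s_h(\gamma_\pi) = 0$ for all $h \notin \pi$, and with
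\begin{align*}
&\gamma_\pi \in H, && s_i(\gamma_\pi) = \ell^ae_1, && s_{i'}(\gamma_\pi) = \ell^ae_2 && \text{if $\pi$ is not mixed,} \\
&\gamma_\pi \in H\gamma, && s_i(\gamma_\pi) = \ell^ae_2, && s_{i'}(\gamma_\pi) = \ell^ae_2 && \text{if $\pi$ is mixed.}
\end{align*}

{\em Step 2: The local characters.} Fix $N$. In a large enough layer of $\wt{K}$, the split places of $R$ have norm $1 \bmod N$, and the inert ones have norm $-1 \bmod N$. Above a split place, take $\eta_w$ totally ramified of order $N$ and $\eta_{\tau w} = 0$. Above an inert place there is a totally ramified character $\chi_w$ of order $N$ with $\tau\chi_w = -\chi_w$, and we take $\eta_w = \chi_w/2$. On $\Sigma \smallsetminus R$ take $\eta_w = 0$. This gives (i).

For $w \in R$, inertia acts unipotently on $V$, so $V_\ell A_{\chi_w}$ has no nonzero inertia coinvariants. By (\ref{inertia}), $\HH^1(\wt{F}_w, A_{\chi_w}[\ell^\infty]) = 0$. Keep the local characters just chosen, and pass to a larger layer $F_N = FK_N$, where $K_N \subset \wt{K}$. If it is large enough, then the cocycles $s_i \bmod N$ extend to cocycles $s_{i,N}$ on $\Gal(K^\Sigma/F_N)$ whose classes satisfy $\tau s_{i,N} = \varepsilon_i s_{i,N}$, vanish at $\Sigma \smallsetminus R$, and lie in $\calL(\chi_w)$ for $w \in R$. Put $c_N := s_{1,N}$.

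For each pair $\pi$, choose a place $x_\pi \notin \Sigma$ of $F_N$, split over $K_N$, at which $\gamma_\pi$ is a Frobenius element in the finite extension cut out by $E[N]$ and the $s_{i,N}$. We take these above distinct places of $K_N$. Let $\Sigma_N$ consist of $\Sigma$ and all the $x_\pi$ and $\tau x_\pi$. Since $\gamma_\pi$ has determinant one, the completion at $x_\pi$ contains $\mu_N$. It therefore has a totally ramified character $\rho_\pi$ of order $N$. Let $\nu_\pi$ be its unramified character sending Frobenius to $1$. For $u \in \{0, 1, \dots, 4t\}$, consider the choice
\[
\eta_{x_\pi} := \rho_\pi + u\nu_\pi, \qquad \eta_{\tau x_\pi} := 0 \qquad \text{for all } \pi,
\]
and let $Z_u$ be the resulting group in (ii). We will show that one of these values of $u$ works.

{\em Step 3: Classes unramified outside $\Sigma$.} Let $z \in \HH^1(F_N, E[N])$ be unramified outside $\Sigma$ and lie in $\calL(0)$ at $\Sigma \smallsetminus R$. By Lemma \ref{local}(ii), its image in $\HH^1(\wt{F}, W)$ is an $N$-torsion element of $\calS_R(\wt{F})$. By Lemma \ref{divisible}, the $s_i$ define a surjection $(\Q_\ell/\Z_\ell)^d \to \calS_R(\wt{F})$, and its kernel is finite because the $s_i$ are independent. The kernel of $\HH^1(F_N, E[N]) \to \HH^1(\wt{F}, W)$ has order at most $(\#W(\wt{F}))^2$, which is finite. Hence
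\begin{equation}
\label{span}
Bz = \sum_i \alpha_i s_{i,N} \qquad \text{for some } \alpha_i \in \Z/N.
\end{equation}
The same facts, together with restriction to inertia at the $2t$ new places, show that each $Z_u$ has a bounded number of generators.

{\em Step 4: Residues and reciprocity.} Let $z \in 2Z_u$. By Lemma \ref{local}(iv), the localizations of $z$ and $\tau z$ at $x_\pi$ are $(\rho_\pi + u\nu_\pi) \cup P_\pi$ and $(\rho_\pi + u\nu_\pi) \cup P'_\pi$ for unique points $P_\pi, P'_\pi \in E[N]$ fixed by $\gamma_\pi$. This defines a homomorphism
\[
\partial\colon 2Z_u \to E[N]^{2t}, \qquad z \mapsto (P_\pi, P'_\pi)_\pi.
\]
If $\partial z = 0$, then (\ref{span}) applies, and $z$ and $\tau z$ are trivial at every $x_\pi$. Evaluating at $\gamma_\pi$ gives $\ell^a\alpha_i = \ell^a\alpha_{i'} = 0$ if $\pi = \{i, i'\}$ is not mixed, and $\ell^a(\alpha_i \pm \alpha_{i'}) = 0$ if it is mixed. So $B\alpha_i = 0$ for all $i \in J$, and therefore
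\begin{equation}
\label{kernel}
B \cdot \ker\partial \subset \langle c_N \rangle.
\end{equation}

For any $z \in 2Z_u$ and $i \in \pi$, the local Tate pairings of $z$ with $s_{i,N}$ sum to zero. They vanish outside $\Sigma_N$, where both classes are unramified. They vanish at $R$ by Lemma \ref{local}(i). At the remaining places other than $x_\pi$ and $\tau x_\pi$, the class $s_{i,N}$ is locally trivial. The two terms that are left say that $P_\pi + \varepsilon_iP'_\pi$ is orthogonal to $s_i(\gamma_\pi)$ under the Weil pairing. If $\pi$ is mixed, we also know that $b$ kills the $e_2$-coordinates of $P_\pi$ and $P'_\pi$. We conclude that
\begin{equation}
\label{reciprocity}
\begin{aligned}
B(P_\pi + \varepsilon P'_\pi) &= 0 && \text{if both signs in $\pi$ equal $\varepsilon$,} \\
BP_\pi = BP'_\pi &= 0 && \text{if $\pi$ is mixed.}
\end{aligned}
\end{equation}

{\em Step 5: The choice of $u$.} Let $\mathcal{N}$ be the kernel of the summation map
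\[
\bigoplus_{u=0}^{4t} \partial(2Z_u) \longrightarrow E[N]^{2t}.\]
Suppose that $(\partial z_u)_u \in \mathcal{N}$. Put $z := \sum z_u$ and $(Q_\pi, Q'_\pi)_\pi := \sum u\,\partial z_u$. The localizations of $z$ and $\tau z$ at $x_\pi$ are the unramified classes $\nu_\pi \cup Q_\pi$ and $\nu_\pi \cup Q'_\pi$. So (\ref{span}) applies to $z$. If both signs in $\pi$ equal $\varepsilon$, evaluating it at $\gamma_\pi$ gives $B(Q_\pi - \varepsilon Q'_\pi) = 0$. The $Q_\pi$ and $Q'_\pi$ also satisfy (\ref{reciprocity}), by linearity. Hence $B\sum u\,\partial z_u = 0$.

Thus $\mathcal{N}$ is stable under $(n_u)_u \mapsto (Bun_u)_u$. Iterating, any $(n_u)_u \in \mathcal{N}$ satisfies $B^i\sum_u u^in_u = 0$ for $0 \leq i \leq 4t$. The Vandermonde determinant of $0, \dots, 4t$ is a nonzero integer, so $\mathcal{N}$ is killed by a power $\ell^e$ that depends neither on $N$ nor on $F_N$.

We claim that $\ell^e$ kills $\partial(2Z_u)$ for some $u$. If not, each of these $4t + 1$ groups contains an element of order $\ell^{e+1}$. These elements define a map $(\Z/\ell^{e+1})^{4t+1} \to E[\ell^{e+1}]^{2t} \simeq (\Z/\ell^{e+1})^{4t}$. Its kernel contains an element of order $\ell^{e+1}$ and embeds in $\mathcal{N}$, which is a contradiction.

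For such a $u$, (\ref{kernel}) shows that $Z_u/(Z_u \cap \langle c_N \rangle)$ has bounded exponent. By Step 3 it has a bounded number of generators, so it has bounded order.
\end{proof}

\section{Splitting genus one curves}
\label{splitsection}

Our rational points come from the following case of the Gross--Zagier--Zhang formula over function fields, which holds in every characteristic.

\begin{theorem}[Qiu]
\label{gz}
Let $F/K$ be a separable quadratic extension of global function fields, and let $E$ be an elliptic curve over $K$. Let $\Omega$ be a finite order character of $\Gal(F^\ab/F)$ which, as a Hecke character, is trivial on $\mathbf{A}_K^\times$. Suppose that $E$ has split multiplicative reduction over $F_v$ at every bad place $v$ of $K$ which does not split in $F$. Suppose also that $\Omega_v = 1$ for an odd number of these places. Then $L(E/F, \Omega, s)$ vanishes to odd order at $s = 1$. If the order is one, then $\Omega$ occurs in $E(F^\ab) \otimes \C$.
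\end{theorem}

We explain how to read this off from \cite{qiu}. Let $\pi$ be the automorphic representation attached to $E$, and let $\mathrm{Ram}$ be the set of places at which $\pi_v \otimes \Omega_v$ has no nonzero $F_v^\times$-invariant functional. By Tunnell and Saito \cite{tunnell, saito}, the root number is $(-1)^{\#\mathrm{Ram}}$. Moreover, $v \in \mathrm{Ram}$ exactly when $v$ is nonsplit, $\pi_v$ transfers to the division algebra, and the transfer has such a functional. At a nonsplit bad place, our hypothesis makes the transfer a character that is trivial on $F_v^\times$. So $\mathrm{Ram}$ is the set of these places with $\Omega_v = 1$. Now apply \cite[Th.\,1.2.1]{qiu} to the incoherent quaternion algebra ramified at $\mathrm{Ram}$. The modularity of $E$ and the nonvanishing of the local periods are explained in \cite[\S\S1.2--1.3]{qiu}. The formula says that the height pairing between the $\Omega$- and $\Omega^{-1}$-components of suitable CM points is a nonzero multiple of $L'(E/F, \Omega, 1)$.

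\begin{theorem}
\label{core}
Let $E/K$ have nonconstant $j$-invariant, let $\ell \neq p$, and let $(F, R)$ be admissible. For every $\xi \in \calS_R(\wt{K})$, there is a cyclic extension $L/F\overline{k}$ of $\ell$-power degree such that $\xi$ maps to zero in $\HH^1(L, E)$.
\end{theorem}

\begin{proof}
By Lemma \ref{divisible}, the restriction of $\xi$ to $\wt{F}$ is the image of $c/\ell^n$ for some $n$ and some $c \in S_R(\wt{F})$ that comes from $\wt{K}$. We may assume that $c$ is not torsion. Fix $N = \ell^m$ and apply Proposition \ref{selmer}. Take the layer $F_N/K_N$ so large that the places in $\Sigma$, their splitting behavior and their reduction types are the same as for $\wt{F}/\wt{K}$, and that $\mu_4 \subset F_N$ if $\ell = 2$.

Apply Theorem \ref{characters} to $F_N/K_N$, $\Sigma_N$ and $(\eta_w)$. It gives a constant extension $F'/F_N$ of large prime degree $r$ and a character $\chi = (1 - \tau)\eta$ of $F'$. We take $r$ so large that it is prime to $2\ell$ and to the degrees of the places in $\Sigma_N$. We also require that restriction from $F_N$ to $F'$ be bijective on $E[N]$-valued classes unramified outside $\Sigma_N$. This holds for large $r$ by the Hochschild--Serre sequence, since the geometric cohomology groups of $E[N]$ on the complement of $\Sigma_N$ are finite. Membership in $\calL(\chi_w)$ can be tested after an extension of degree prime to $\ell$. So the group $Z$ is identified with the group defined by the same conditions over $F'$.

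Let $L'/F'$ be the extension cut out by $\chi$. It is cyclic of degree $N$, being totally ramified at $R$. Let $\psi$ be a character of $\Z/N$ of order greater than $2$. The Hecke character $\psi\chi$ is trivial on the ideles of the fixed field of $\tau$. It is ramified at $R$ and locally trivial at $\Sigma \smallsetminus R$. By Definition \ref{admissible}(b), Theorem \ref{gz} applies to it. The order of vanishing is odd and at most one, so $\psi$ occurs in $A_\chi(F') \otimes \C$.

Consequently the characteristic polynomial of $\sigma$ on $A_\chi(F') \otimes \Q$ is divisible by the cyclotomic polynomials $\Phi_{\ell^i}$ for $2 \leq i \leq m$. It does not vanish at $1$, and $\Phi_{\ell^i}(1) = \ell$. So the global group $\calL(\chi) \subset \HH^1(F', E[N])$ has order
\[
\#\left(A_\chi(F')/\lambda A_\chi(F')\right) \geq \left|\det(\sigma - 1 \mid A_\chi(F') \otimes \Q)\right| \geq N/\ell.
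\]
By Lemma \ref{local}(iii), its elements are unramified outside $\Sigma_N$ and at most four $N$-quiet places. At each of the latter, the unramified classes have index $\#E(F'_w)[N] \leq \beta$ in $\HH^1(F'_w, E[N])$. It follows that $\#(\calL(\chi) \cap Z) \geq N/(\ell\beta^4)$, and hence that
\[
\#\left(\calL(\chi) \cap \langle c_N \rangle\right) \geq \frac{N}{\ell\beta^4B}.
\]
The group $\langle c_N \rangle$ is cyclic of order at most $N$. So $\ell^ec_N \in \calL(\chi)$ for an exponent $e$ independent of $N$. Now take $m \geq n + e$. Then $\ell^{m-n}c_N$ lies in $\calL(\chi)$, and its image in $\HH^1(F\overline{k}, W)$ is that of $\xi$. By (\ref{visible}), the field $L := L'\overline{k}$ has the required property.
\end{proof}

It remains to find admissible pairs inside $K^\ab$. Let $K^\met := (K^\ab)^\ab$, the maximal Galois extension of $K$ with metabelian group. Say that a class with coefficients in $W$ or $E$, over a subfield of $K^\met$, is {\em split by $K^\met$} if it maps to zero in $\HH^1(K^\met, E)$. Sums of such classes are again split by $K^\met$. If Theorem \ref{core} is applied to a quadratic extension $F/K_1$ with $K \subset K_1 \subset F \subset K^\ab$, then $L \subset K^\met$.

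We will use the classical Grunwald--Wang theorem \cite[Ch.\,X]{artintate}. For function fields it has no exceptional case: finitely many local characters with values in $\Z/n$ always come from a global one.

\begin{lemma}
\label{easy}
Let $E$ be any elliptic curve over a global function field $K$. Every $p$-primary element of $\HH^1(K, E)$ vanishes over the perfect closure of $K^\met$. If $j(E)$ is a constant different from $0$ and $1728$, then every element of order prime to $p$ is split by $K^\met$.
\end{lemma}

\begin{proof}
Over the perfect closure of $K$, a class killed by $p^n$ lifts to the cohomology of the Galois module $E(\overline{K})[p^n]$. This module is cyclic, so the action on it becomes trivial over $K^\ab$. The lift then becomes a homomorphism to an abelian group, and so vanishes over $K^\met$. In the second case, $E$ is a quadratic twist of a constant curve. So $E[n]$ is constant over $K^\ab$ for $p \nmid n$, and the same argument applies without passing to the perfect closure.
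\end{proof}

From now on $j(E)$ is nonconstant, $\infty$ is a pole of $j(E)$ in $K$, and $q_\infty$ is its norm.

\begin{lemma}
\label{awayfrominfinity}
Let $\ell \neq p$ be odd, and let $K_0/K$ be abelian of odd degree. If $\xi \in \HH^1(\wt{K}_0, W)$ is trivial at all places above $\infty$, then it is split by $K^\met$.
\end{lemma}

\begin{proof}
Choose a finite set $R_0$ of places of $K$, containing a good place but not $\infty$, such that $\xi$ is locally trivial away from $R_0$. Choose a cyclic extension $K'/K$ of degree $\ell - 1$ in which $\infty$ and the places of $R_0$ are inert. Choose a separable quadratic extension $F_0/K$ that is split at $R_0$ and at the bad places other than $\infty$, is ramified at $\infty$, and over which $E$ is multiplicative above $\infty$. The last two conditions can be met because $E$ is a quadratic twist of a Tate curve at $\infty$.

Put $K_1 := K_0K'$ and $F := K_1F_0 \subset K^\ab$. Let $R$ be the set of places of $\wt{K}_1$ above $R_0$ at which $E$ is not additive. By (\ref{inertia}), $\xi$ restricts to an element of $\calS_R(\wt{K}_1)$. The places of $R$ split in $\wt{F}$, and their residue fields contain $\mu_\ell$. The bad places of $\wt{K}_1$ that do not split in $\wt{F}$ are those above $\infty$, and they ramify. Their number is odd, because $K'$ has one place above $\infty$ and $\wt{K}_1/K'$ is a union of Galois extensions of odd degree. At these places $E$ is split multiplicative over $\wt{F}$, since $\ell - 1$ is even. So $(F, R)$ is admissible over $K_1$, and Theorem \ref{core} applies.
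\end{proof}

\begin{proposition}
\label{odd}
If $\ell \neq p$ is odd, then every $\xi \in \HH^1(K, W)$ is split by $K^\met$.
\end{proposition}

\begin{proof}
If $E$ is additive at $\infty$, then (\ref{inertia}) allows us to apply Lemma \ref{awayfrominfinity} with $K_0 = K$. Otherwise, the Tate uniformization identifies $W_{I_\infty}$ with $\Q_\ell/\Z_\ell$. Frobenius acts on this group by $1$ if the reduction is split, and by $-1$ if it is not.

Suppose that the reduction is split, and let $e$ be the $\ell$-part of $q_\infty - 1$. The restriction of $\xi$ to inertia is a Frobenius-invariant element of $\HH^1(I_\infty, W) = \Hom(I_\infty, \Q_\ell/\Z_\ell)$, so its order divides $e$. Choose a cyclic extension $K_0/K$ of degree $e$ that is totally ramified at $\infty$. Over $\wt{K}_0$, the class $\xi$ is unramified, hence trivial, above $\infty$. So Lemma \ref{awayfrominfinity} applies.

Suppose that the reduction is nonsplit. If $q_\infty \not\equiv -1 \bmod \ell$, then $\HH^1(\wt{K}_v, W) = 0$ for $v \mid \infty$ by (\ref{inertia}), and we are done as before. So assume that $q_\infty \equiv -1 \bmod \ell$. Choose a cyclic cubic extension $K_0/K$ that is split at $\infty$. The set $P$ of places of $\wt{K}_0$ above $\infty$ has odd cardinality, at least $3$. Choose a separable quadratic extension $F_0/K$ that is inert at $\infty$, split at the other bad places, and ramified at some good place. Put $F := K_0F_0 \subset K^\ab$.

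For every two-element subset $R \subset P$, the pair $(F, R)$ is admissible over $K_0$. Given $v \in P$, choose such an $R$ containing $v$. By Lemma \ref{divisible}, there is $\xi^{(v)} \in \calS_R(\wt{K}_0)$ which agrees with $\xi$ at $v$ and is trivial at all other places. Theorem \ref{core} shows that it is split by $K^\met$. By Lemma \ref{awayfrominfinity}, so is $\xi - \sum_{v \in P} \xi^{(v)}$, and hence so is $\xi$.
\end{proof}

\begin{proposition}
\label{two}
Let $\ell = 2 \neq p$, and suppose that $\infty$ has odd degree and that $E$ is split multiplicative there. Then every $\xi \in \HH^1(K, W)$ is split by $K^\met$.
\end{proposition}

\begin{proof}
Let $e \geq 2$ be the $2$-part of $q_\infty - 1$. As in the previous proof, the restriction of $\xi$ to $I_\infty$ has order dividing $e$. Let $R_0$ be a finite set of places of $K$, containing a good place but not $\infty$, such that $E$ is good and $\xi$ is unramified outside $R_0 \cup \{\infty\}$. Choose a cyclic extension $F/K$ of degree $e$ that is totally ramified at $\infty$ and split completely at $R_0$. Let $K_1$ be its subfield with $[F : K_1] = 2$, and let $R$ be the set of places of $\wt{K}_1$ above $R_0$ at which $E$ is not additive.

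Since $\infty$ has odd degree, only one place of $\wt{K}_1$ lies above it. Hence $(F, R)$ is admissible over $K_1$. The ramification index of $K_1/K$ at $\infty$ is $e/2$, so $2\xi$ restricts to an element of $\calS_R(\wt{K}_1)$. This group is divisible, so $2\xi = 2\xi'$ for some $\xi' \in \calS_R(\wt{K}_1)$. By Theorem \ref{core}, $\xi'$ is split by $K^\met$.

Finally, $\xi - \xi'$ defines a genus one curve of period at most $2$ over $K_1\overline{k}$. That field has trivial Brauer group, so the curve carries a line bundle of degree two. It therefore has a point over an extension of $K_1\overline{k}$ of degree at most two, and such an extension lies in $K^\met$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Decompose the class of $X$ in $\HH^1(K, E)$ into its primary components. For $\ell \neq p$, the $\ell$-primary component lifts to $\HH^1(K, E[\ell^\infty])$. If $j(E)$ is constant, it is split by $K^\met$ by Lemma \ref{easy}. If $j(E)$ is nonconstant, the same follows from Proposition \ref{odd} for odd $\ell$. A nonzero $2$-primary component occurs only in case (ii), where Proposition \ref{two} applies. The $p$-primary component vanishes over the perfect closure of $K^\met$ by Lemma \ref{easy}.

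So $X$ has a point over that perfect closure, and over $K^\met$ itself if the period is prime to $p$. The normal closure of the field of definition of this point is the required extension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
We use a local obstruction, as in \cite{clark}. Let $\ell \geq 5$ be prime to $p$ and to $\#k - 1$, and such that the geometric monodromy group of $E[\ell]$ is $\SL_2(\mathbf{F}_\ell)$. By the Chebotarev theorem there is a good place $x$, of norm $q_x \not\equiv 1 \bmod \ell$, at which Frobenius has a nonzero fixed vector on $E[\ell]$. Then $\HH^1(K_x, E[\ell])$ contains a ramified class.

The Galois image contains $-1$, so restriction to $K(E[\ell])$ is injective on $\HH^1(K, E[\ell])$. Hence a global class that is locally trivial away from $x$ is zero. By Poitou--Tate duality, $\HH^1(K, E[\ell]) \to \HH^1(K_x, E[\ell])$ is surjective. Choose a global class $z$ that is ramified at $x$.

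In a finite abelian extension of $K$, the ramification index at $x$ divides $p^i(q_x - 1)$ for some $i$, and so is prime to $\ell$. Thus $z$ stays ramified above $x$. The Kummer class of a rational point is unramified at every good place. So the torsor defined by $z$ has period $\ell$ and is nontrivial over every abelian extension of $K$.
\end{proof}

\end{document}
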